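\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bN}{\mathbb N}
\newcommand{\av}{\mathbb E_m}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\ball}{ball}
\DeclareMathOperator{\re}{Re}

\title[Weak compactness and interpolation]{Weak compactness and interpolation for complete Pick algebras and nest algebras}
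\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that every bounded sequence of linear functionals on the multiplier algebra of a
  normalized complete Pick space has a subsequence that is weakly convergent or interpolating.
  Hence these algebras are Grothendieck spaces with Pe\l czy\'nski's property (V), which extends
  Bourgain's theorem on $H^\infty$. We prove the same for all nest algebras and for Arveson's
  noncommutative $H^\infty$. As an application, either a complete Pick space equals its multiplier
  algebra, or the maximal ideal space of that algebra contains $\beta\bN$. This answers three
  questions of Aleman, Hartz, M\textsuperscript{c}Carthy and Richter about Salas spaces.
\end{abstract}

\maketitle

\section{Introduction}

A sequence in the unit disc $\bD$ that tends to the boundary has a subsequence on which any bounded
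data can be matched by a function in $H^\infty$, and the function can be chosen to depend linearly on
the data \cite[Chapter VII]{Garnett}. Bourgain \cite{Bourgain83} proved a much deeper statement, in
which point evaluations are replaced by arbitrary functionals. Let us call a bounded sequence
$(\rho_k)$ in the dual of a Banach space $\cA$ \emph{interpolating} if there is a bounded linear map
$E:\ell^\infty\to\cA$ such that
\begin{equation*}
  \rho_k(E\lambda)=\lambda_k \qquad (\lambda\in\ell^\infty,\ k\in\bN).
\end{equation*}
In an equivalent form, Bourgain's theorem says that every bounded sequence in $(H^\infty)^*$ has a
subsequence that is weakly convergent or interpolating. Pfitzner \cite{Pfitzner} obtained the
corresponding result for von Neumann algebras; see also \cite{FP}, and \cite{GK} for a survey.

The algebra $H^\infty$ is the basic example of the multiplier algebra $\Mult(\cH)$ of a complete Pick
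space $\cH$. Other examples come from the Dirichlet space and from the Drury--Arveson space in any
number of variables; definitions are recalled in Section~\ref{sec:prelim}. Interpolating sequences of
point evaluations on these algebras were characterized in \cite{AHMR19}. Results on their preduals,
and on the dual of the norm closure of the polynomials, can be found in \cite{KY} and \cite{CD}.
Bourgain's argument depends on boundary values and conjugate functions, which a general complete Pick
space does not have. Our main result is that his theorem holds nevertheless.

\begin{thm}
  \label{thm:main}
  Let $\cH$ be a normalized complete Pick space. Then every bounded sequence in $\Mult(\cH)^*$ has a
  subsequence that is weakly convergent or interpolating.
\end{thm}

The functionals are not assumed to be multiplicative or weak-$*$ continuous. To our knowledge, the
theorem and the following corollary are new already for the Dirichlet space and the Drury--Arveson space.

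\begin{cor}
  \label{cor:main}
  Let $\cA=\Mult(\cH)$, where $\cH$ is a normalized complete Pick space.
  \begin{enumerate}[label=\normalfont{(\alph*)}]
    \item An operator from $\cA$ into a Banach space is either weakly compact or bounded below on a
      subspace isomorphic to $\ell^\infty$. In particular, $\cA$ has property \textup{(V)} of
      Pe\l czy\'nski \cite{Pelczynski}.
    \item $\cA$ is a Grothendieck space: weak-$*$ convergent sequences in $\cA^*$ converge weakly.
    \item $\cA^*$ is weakly sequentially complete.
    \item Every Banach space quotient of $\cA$ is reflexive or contains $\ell^\infty$.
  \end{enumerate}
\end{cor}

Commutativity is not essential for this phenomenon. For Arveson's finite subdiagonal algebras
\cite{Arveson}, also known as noncommutative $H^\infty$ algebras, Ueda \cite{Ueda} showed that the
predual has property (V$^*$). This is the counterpart of Theorem~\ref{thm:main} for weak-$*$
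continuous functionals. We remove the continuity assumption, and we also treat nest algebras.

\begin{thm}
  \label{thm:nc}
  The conclusions of Theorem~\ref{thm:main} and Corollary~\ref{cor:main} hold for every nest algebra,
  for every finite subdiagonal algebra, and for $H^\infty(\bD,B(\ell^2))$.
\end{thm}

This statement contains both Bourgain's theorem and Pfitzner's theorem for $B(\ell^2)$. Neither is used
in the proof.

Our starting point was a question of Aleman, Hartz, M\textsuperscript{c}Carthy and Richter
\cite[Section 5]{AHMR}. From a weighted shift of Salas \cite{Salas}, they obtained rotationally
invariant complete Pick spaces of continuous functions on $\overline\bD$ for which the corona theorem
fails, and named them \emph{Salas spaces}. They asked whether the multiplier algebra of such a space is
separable, whether its maximal ideal space is metrizable, and whether the latter has the cardinality
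$\mathfrak c$ of the continuum. The answers follow from a dichotomy for all complete Pick spaces.

\begin{thm}
  \label{thm:dichotomy}
  For a normalized complete Pick space $\cH$, exactly one of the following holds.
  \begin{enumerate}[label=\normalfont{(\roman*)}]
    \item $\Mult(\cH)=\cH$, with equivalent norms.
    \item There is an interpolating sequence of characters on $\Mult(\cH)$. Thus $\ell^\infty$ is a
      quotient algebra of $\Mult(\cH)$, and the maximal ideal space contains a copy of $\beta\bN$.
  \end{enumerate}
\end{thm}

\begin{cor}
  \label{cor:salas}
  The multiplier algebra of a Salas space is not separable. Its maximal ideal space is not metrizable
  and has cardinality $2^{\mathfrak c}$. In fact, the fiber over each point of the unit circle contains
  a copy of $\beta\bN$.
\end{cor}

The overall plan is Bourgain's. One proves a uniform version of Havin's lemma \cite{Havin} for many
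functions at once, and then applies it repeatedly in a gliding hump argument. We call this uniform
statement the cut-off property, and most of the work lies in establishing it. For complete Pick spaces
this is done in Section~\ref{sec:pick}, where we adapt the analytic cut-offs of Bourgain
\cite{Bourgain84} and Kislyakov \cite{Kislyakov} to a setting without boundary moduli.
Section~\ref{sec:main} contains the gliding hump argument. Section~\ref{sec:nc} gives a different proof
of the cut-off property for the noncommutative algebras, and Section~\ref{sec:spectrum} deals with
maximal ideal spaces.

\section{Preliminaries}
\label{sec:prelim}

The letter $C$ stands for absolute constants, and $\ball(\cA)$ is the closed unit ball of $\cA$.
Given $x_1,\ldots,x_n$, we write $\av x_m=\frac1n\sum_{m=1}^n x_m$. The symbol $\cA^*$ always denotes
the dual space. For an algebra of operators we put $\cA^\dagger=\{a^*:a\in\cA\}$.

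\subsection{Complete Pick spaces}

By a theorem of Agler and M\textsuperscript{c}Carthy \cite{AM}, the \emph{normalized complete Pick
spaces} on a set $X$ are the reproducing kernel Hilbert spaces $\cH$ with kernel
\begin{equation*}
  k(x,y)=\frac{1}{1-\langle b(x),b(y)\rangle},
\end{equation*}
where $b$ maps $X$ into the open unit ball of a Hilbert space and $b(x_0)=0$ for some $x_0\in X$.
The reader may take this as the definition. Note that $k(\cdot,x_0)=1$.

We identify a multiplier $\varphi$ with the operator $M_\varphi$, so that $\Mult(\cH)$ is a weak-$*$
closed subalgebra of $B(\cH)$. The norm of a multiplier, or of a column of multipliers, is written
$\|\cdot\|$. The norm of $\cH$, or of a direct sum of copies of $\cH$, is written $\|\cdot\|_\cH$.
Kernel functions are multipliers, so $\Mult(\cH)$ is a dense subspace of $\cH$.

A column $\Phi$ satisfies $\|\Phi\|\le t$ if and only if $k(x,y)(t^2I-\Phi(x)\Phi(y)^*)$ is a positive
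kernel. Hence $\|\Phi\|$ is the supremum of the multiplier norms of $\Phi|_F$ on $\cH|_F$, taken over
finite sets $F\subset X$ containing $x_0$. Each $\cH|_F$ is again a normalized complete Pick space.

We use two further results. In both, $\cH$ is a normalized complete Pick space.

\begin{thm}[McCullough--Trent \cite{MT}]
  \label{thm:MT}
  Let $\cE$ be a Hilbert space, and let $\cN\subset\cH\otimes\cE$ be a closed subspace that is invariant
  under $\Mult(\cH)$. Then the orthogonal projection onto $\cN$ equals $M_\Phi M_\Phi^*$ for some
  Hilbert space $\cF$ and some multiplier $\Phi$ from $\cH\otimes\cF$ to $\cH\otimes\cE$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{AHMR}}]
  \label{thm:smirnov}
  Each $f\in\cH$ is of the form $\varphi/(1-\psi)$, where $\varphi,\psi\in\Mult(\cH)$, $\|\psi\|\le1$ and
  $\psi(x_0)=0$.
\end{thm}

\subsection{Accretive operators}

Let $\Pi$ be the open right half-plane. A bounded operator $B$ is \emph{strictly accretive} if
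$\re B\ge\gamma$ for some $\gamma>0$. Its Cayley transform then has norm less than $1$. By von Neumann's
inequality, $\|f(B)\|\le\sup_\Pi\|f\|$ for every holomorphic function $f$ on $\Pi$, scalar or Hilbert
space valued. By And\^o's inequality \cite{Ando}, $\|f(B_1,B_2)\|\le\sup_{\Pi^2}|f|$ for commuting
strictly accretive $B_1,B_2$ and scalar holomorphic $f$.

\subsection{The cut-off property}

\begin{defn}
  A closed unital algebra $\cA\subset B(\cK)$ has the \emph{cut-off property} if for all
  $\eta,\theta>0$ there is $\delta>0$ with the following property. For any $n$ and any
  $a_1,\ldots,a_n\in\ball(\cA)$ with $\|\av a_m^*a_m\|\le\delta$, there are
  $c_1,\ldots,c_n\in\ball(\cA)$ such that
  \begin{equation}
    \label{eq:cutoff}
    \|a_mc_m\|\le\eta\quad(1\le m\le n)
    \qquad\text{and}\qquad
    \|\av(1-c_m)^*(1-c_m)\|\le\theta .
  \end{equation}
\end{defn}

Thus $c_m$ nearly annihilates $a_m$, while on average it is close to $1$. It suffices to check the second
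inequality one state at a time.

\begin{lem}
  \label{lem:minimax}
  Let $\cA$ be a weak-$*$ closed unital subalgebra of a von Neumann algebra $\cM$, and let
  $a_1,\ldots,a_n\in\cM$. Let $\Omega$ be a convex set of normal states such that
  $\|x\|=\sup_{\omega\in\Omega}\omega(x)$ for all positive $x\in\cM$. Suppose that for each
  $\omega\in\Omega$ there are $c_m\in\ball(\cA)$ with $\|a_mc_m\|\le\eta$ and
  $\av\,\omega((1-c_m)^*(1-c_m))\le\theta$. Then there are $c_m\in\ball(\cA)$ satisfying
  \eqref{eq:cutoff}.
\end{lem}

\begin{proof}
  The tuples $(c_m)$ in $\ball(\cA)^n$ with $\|a_mc_m\|\le\eta$ form a weak-$*$ compact convex set. The
  quantity $\av\,\omega((1-c_m)^*(1-c_m))$ is convex and weak-$*$ lower semicontinuous in $(c_m)$, and
  affine in $\omega$. Now apply the minimax theorem \cite{Fan}.
\end{proof}

\section{Cut-offs in complete Pick spaces}
\label{sec:pick}

We first work on a finite set $X$. Then $\cH=\Mult(\cH)$ as vector spaces, and the functional calculus
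of multipliers is pointwise composition. The following lemma provides a substitute for the analytic
function with real part $|h|$. Its proof uses a square function estimate in the style of McIntosh
\cite{McIntosh}.

\begin{lem}
  \label{lem:majorant}
  Let $\cH$ be a normalized complete Pick space on a finite set, let $h\in\cH^d$ be a column, and let
  $\gamma>0$. Define $V=\gamma+(M_h^*M_h)^{1/2}1\in\cH$. Then
  \begin{equation*}
    \re M_V\ge\gamma,\qquad \|V\|_\cH\le\gamma+\|h\|_\cH,\qquad \|h/V\|\le C_0,
  \end{equation*}
  where $C_0$ is an absolute constant.
\end{lem}

\begin{proof}
  Put $T=M_h^*M_h$. Since $\|T^{1/2}1\|_\cH=\|h\|_\cH$, the second inequality is clear.

  For $\mu>0$, let $p_\mu=\mu^2(\mu^2+T)^{-1}1$. The graph $\{(f,hf/\mu):f\in\cH\}$ is an invariant
  subspace of $\cH\otimes\bC^{1+d}$, and the orthogonal projection of $(1,0)$ onto it is
  $(p_\mu,hp_\mu/\mu)$. By Theorem~\ref{thm:MT}, this column equals $\Phi(\cdot)\Phi(x_0)^*e_1$ for a
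  contractive multiplier $\Phi$, where $e_1$ is the first basis vector of $\bC^{1+d}$. Therefore
  \begin{equation}
    \label{eq:p}
    \|p_\mu\|\le1,\qquad\|hp_\mu\|\le\mu .
  \end{equation}
  The identity $\sqrt x=\frac2\pi\int_0^\infty x(x+\mu^2)^{-1}\,d\mu$ gives
  $V=\gamma+\frac2\pi\int_0^\infty(1-p_\mu)\,d\mu$. Every contraction $p$ satisfies
  $(1-p)^*(1-p)\le2\re(1-p)$, so
  \begin{equation}
    \label{eq:re}
    \re\langle Vf,f\rangle\ge\gamma\|f\|_\cH^2+\frac1\pi\int_0^\infty\|(1-p_\mu)f\|_\cH^2\,d\mu
    \qquad(f\in\cH).
  \end{equation}
  This proves the first inequality. In particular $V$ is invertible, and $N=\|h/V\|$ is finite.

  Let $\lambda,K>0$, and put
  \begin{equation*}
    q_\lambda=\frac{\lambda}{\lambda+V},\qquad P=\frac1{K\lambda}\int_0^{K\lambda}p_\mu\,d\mu .
  \end{equation*}
  Von Neumann's inequality gives $\|q_\lambda\|\le1$ and $\|Vq_\lambda\|\le\lambda$, whence
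  $\|hq_\lambda\|\le N\lambda$. By \eqref{eq:p}, $\|hP\|\le K\lambda$. By the Cauchy--Schwarz inequality
  and \eqref{eq:re},
  \begin{equation*}
    \|(1-P)q_\lambda f\|_\cH^2\le\frac{\pi}{K\lambda}\re\langle Vq_\lambda f,q_\lambda f\rangle
    \le\frac\pi K\|f\|_\cH^2 .
  \end{equation*}
  Since $hq_\lambda^2=(hP)q_\lambda^2+(hq_\lambda)(1-P)q_\lambda$, we obtain
  \begin{equation}
    \label{eq:scale}
    \|hq_\lambda^2\|\le\lambda N',\qquad\text{where } N'=K+(\pi/K)^{1/2}N .
  \end{equation}

  It remains to add up the scales. Let $\phi_\lambda(z)=(\lambda z)^{1/2}/(\lambda+z)$. For $z\in\Pi$,
  \begin{equation*}
    \int_0^\infty|\phi_\lambda(z)|^2\,\frac{d\lambda}\lambda
    \le\int_0^\infty\frac{|z|\,d\lambda}{\lambda^2+|z|^2}=\frac\pi2,
    \qquad
    \frac1z=6\int_0^\infty\frac{\lambda z\,d\lambda}{(\lambda+z)^4}.
  \end{equation*}
  By the first formula and von Neumann's inequality,
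  $\int_0^\infty\|\phi_\lambda(B)f\|^2\,d\lambda/\lambda\le\frac\pi2\|f\|^2$ for every strictly accretive
  $B$. By the second formula and commutativity, for $f\in\cH$ and $g\in\cH^d$ we have
  \begin{equation*}
    \langle (h/V)f,g\rangle=6\int_0^\infty
    \Big\langle\frac{hq_\lambda^2}{\lambda}\,\phi_\lambda(M_V)f,\ \phi_\lambda(M_V^*\otimes I)g\Big\rangle
    \,\frac{d\lambda}\lambda .
  \end{equation*}
  Together with \eqref{eq:scale}, this shows that $N\le3\pi N'$. Taking $K=36\pi^3$, we get
  $N\le3\pi K+N/2$, so $N\le6\pi K$.
\end{proof}

\begin{thm}
  \label{thm:pick_cutoff}
  Let $\cH$ be a normalized complete Pick space on any set, and let $\eta,\delta>0$. If
  $a_1,\ldots,a_n\in\ball(\Mult(\cH))$ and $\|\av a_m^*a_m\|\le\delta$, then there are
  $c_m\in\ball(\Mult(\cH))$ satisfying \eqref{eq:cutoff} with $\theta=C\eta^{-2}\delta^{1/2}$.
  In particular, $\Mult(\cH)$ has the cut-off property.
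\end{thm}

\begin{proof}
  The hypotheses and the conclusion are bounds on the norms of certain columns of multipliers. Suppose
  that the result is known on each finite set $F\subset X$ containing $x_0$. The resulting functions
  $c_m^F$ are bounded by $1$, and a pointwise cluster point as $F$ increases solves the problem on $X$.
  So we may assume that $X$ is finite.

  Every state on $B(\cH)$ is then of the form $x\mapsto\sum_i\langle xh_i,h_i\rangle$ for a column
  $h\in\cH^d$ with $\|h\|_\cH=1$. Fix such an $h$. By Lemma~\ref{lem:minimax}, it is enough to find
  contractive multipliers $c_m$ with $\|a_mc_m\|\le\eta$ and $\av\|(1-c_m)h\|_\cH^2\le\theta$.

  Apply Lemma~\ref{lem:majorant} to $h$ with $\gamma=1$ to obtain $V$. Apply it again to $a_mV$ with
  $\gamma=\sqrt\delta$ to obtain $U_m$. Then $\|V\|_\cH\le2$, the norms $\|h/V\|$ and $\|a_mV/U_m\|$ are at
  most $C_0$, and
  \begin{equation}
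    \label{eq:U}
    \av\|U_m\|_\cH\le\sqrt\delta+\big(\av\|a_mV\|_\cH^2\big)^{1/2}\le3\sqrt\delta .
  \end{equation}
  Let $s_m=U_m^{1/2}V^{-1/2}$. The function $z^{1/2}w^{-1/2}$ maps $\Pi^2$ into $\Pi$, so And\^o's
  inequality gives
  \begin{equation}
    \label{eq:ando}
    \|f\circ s_m\|\le\sup_\Pi|f|\qquad(f\in H^\infty(\Pi)).
  \end{equation}
  Put $t=(2+C_0)/\eta$ and define
  \begin{equation*}
    c_m=\frac1{1+ts_m}.
  \end{equation*}
  By \eqref{eq:ando}, $\|c_m\|\le1$.

  We drop the index $m$ for a moment. Since $a=(aV/U)s^2$, we have
  \begin{equation*}
    ac=a\,\frac{s(2+s)}{(1+s)^2(1+ts)}+\frac{aV}{U}\,\frac{s^2}{(1+s)^2(1+ts)} .
  \end{equation*}
  The two rational functions of $s$ are bounded on $\Pi$ by $2/t$ and $1/t$, respectively. Hence
  $\|ac\|\le(2+C_0)/t=\eta$.

  Next, $s^2V=U$, so for every $\sigma>0$,
  \begin{equation*}
    sV=\frac{s}{1+\sigma s}\,V+\frac{\sigma}{1+\sigma s}\,U .
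  \end{equation*}
  By \eqref{eq:ando}, $\|sV\|_\cH\le\sigma^{-1}\|V\|_\cH+\sigma\|U\|_\cH$. Optimizing in $\sigma$ gives
  $\|sV\|_\cH^2\le4\|U\|_\cH\|V\|_\cH$. Finally, $(1-c)h=t\,(h/V)\,c\,sV$. Using \eqref{eq:U}, we conclude that
  \begin{equation*}
    \av\|(1-c_m)h\|_\cH^2\le t^2C_0^2\,\av\|s_mV\|_\cH^2\le24\,t^2C_0^2\sqrt\delta . \qedhere
  \end{equation*}
\end{proof}

\section{Proof of Theorem \ref{thm:main} and its corollary}
\label{sec:main}

In this section, $\cA\subset B(\cK)$ is a closed unital algebra that satisfies the following condition.
\begin{equation}
  \tag{$*$}\label{eq:star}
  \parbox{0.82\textwidth}{$\cA$ has the cut-off property, and either $\cA$ is commutative or
  $\cA^\dagger$ also has the cut-off property.}
\end{equation}

For $\varepsilon>0$, call a set $L\subset\ball(\cA^*)$ \emph{$\varepsilon$-wide} if for every $\delta>0$
there are finitely many $a_1,\ldots,a_n\in\ball(\cA)$, repetitions allowed, such that
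\begin{equation*}
  \|\av(a_m^*a_m+a_ma_m^*)\|\le\delta
  \qquad\text{and}\qquad
  \sup_{\rho\in L}|\rho(a_m)|>\varepsilon\quad(1\le m\le n).
\end{equation*}
Part (a) of the next lemma is a form of the weak compactness criterion of Akemann \cite{Akemann} and
Jarchow \cite{Jarchow}.

\begin{lem}
  \label{lem:wide}
  Let $L\subset\ball(\cA^*)$.
  \begin{enumerate}[label=\normalfont{(\alph*)}]
    \item If $L$ is not relatively weakly compact, then $L$ is $\varepsilon$-wide for some $\varepsilon>0$.
    \item If $L$ is $\varepsilon$-wide and is a union of finitely many sets, then one of these sets is
      $\varepsilon$-wide.
  \end{enumerate}
\end{lem}

\begin{proof}
  (a) Suppose that $L$ is not $\varepsilon$-wide, and let
  \begin{equation*}
    S=\Big\{a\in\ball(\cA):\sup_{\rho\in L}|\rho(a)|>\varepsilon\Big\}.
  \end{equation*}
  There is $\delta>0$ such that every convex combination of the positive operators $a^*a+aa^*$, $a\in S$,
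  has norm at least $\delta$. Separate these combinations from the open convex set of self-adjoint
  operators with spectrum in $(-\infty,\delta)$. This gives a state $\omega$ on $B(\cK)$ such that the
  Hilbertian seminorm $|a|_\omega=\omega(a^*a+aa^*)^{1/2}$ is at least $\sqrt\delta$ on $S$. Considering
  elements of norm one in $S$ and outside $S$ separately, we see that
  \begin{equation*}
    |\rho(a)|\le\varepsilon\|a\|+\delta^{-1/2}|a|_\omega\qquad(a\in\cA,\ \rho\in L).
  \end{equation*}
  By the Hahn--Banach theorem, $L\subset\varepsilon\ball(\cA^*)+W$, where $W$ is the set of functionals
  dominated by $\delta^{-1/2}|\cdot|_\omega$. The set $W$ is a bounded linear image of a Hilbert ball, so it is
  weakly compact. If this holds for every $\varepsilon>0$, then $L$ is relatively weakly compact by
  Grothendieck's lemma \cite[Chapter XIII]{Diestel}.

  (b) Let $L=L^1\cup\dots\cup L^N$, and take $a_1,\ldots,a_n$ as in the definition for a given $\delta$.
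  For some $i$, at least $n/N$ of the indices $m$ satisfy $\sup_{\rho\in L^i}|\rho(a_m)|>\varepsilon$. The
  average of $a_m^*a_m+a_ma_m^*$ over these indices has norm at most $N\delta$. One value of $i$ occurs
  for arbitrarily small $\delta$.
\end{proof}

\begin{lem}
  \label{lem:step}
  Assume \eqref{eq:star}. Let $L\subset\ball(\cA^*)$ be $\varepsilon$-wide, and let $\alpha>0$. Then there are
  $x\in\cA$, $\rho'\in L$, a linear contraction $\Theta:\cA\to\cA$ and an $\varepsilon$-wide set
  $L'\subset L$ such that
  \begin{enumerate}[label=\normalfont{(\roman*)}]
    \item $|\rho'(x)|\ge\varepsilon/8$;
    \item $\|\lambda x+\Theta(y)\|\le1$ whenever $|\lambda|\le1$ and $y\in\ball(\cA)$;
    \item $\|\rho\circ\Theta-\rho\|\le\alpha$ for all $\rho\in L'$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Let $\eta=\varepsilon/6$ and $\theta=\alpha^2$. Choose $\delta$ from the cut-off property of $\cA$, and also
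  from that of $\cA^\dagger$ if $\cA$ is not commutative. Take $a_1,\ldots,a_n$ as in the definition of
  wideness, and choose $\rho_m\in L$ with $|\rho_m(a_m)|>\varepsilon$. Let $c_m\in\ball(\cA)$ satisfy
  \eqref{eq:cutoff}.

  If $\cA$ is commutative, put $r_m=c_m$. Otherwise, apply the cut-off property of $\cA^\dagger$ to the
  $a_m^*$ and take adjoints. This gives $r_m\in\ball(\cA)$ with $\|\av(1-r_m)(1-r_m)^*\|\le\theta$. In both
  cases $\|r_ma_m\|\le\eta$. Define
  \begin{equation*}
    x_m=\frac{1-r_m}2\,a_m\,\frac{1-c_m}2,\qquad
    \Theta_m(y)=\frac{1+r_m}2\,y\,\frac{1+c_m}2 .
  \end{equation*}
  Then $\|4x_m-a_m\|\le3\eta=\varepsilon/2$, so $|\rho_m(x_m)|\ge\varepsilon/8$. Moreover,
  \begin{equation*}
    \lambda x_m+\Theta_m(y)=
    \begin{pmatrix}\frac{1-r_m}2&\frac{1+r_m}2\end{pmatrix}
    \begin{pmatrix}\lambda a_m&0\\0&y\end{pmatrix}
    \begin{pmatrix}\frac{1-c_m}2\\[2pt]\frac{1+c_m}2\end{pmatrix},
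  \end{equation*}
  and the row and the column are contractions by the parallelogram law. Thus (i) and (ii) hold for
  $x_m$, $\rho_m$ and $\Theta_m$, for every $m$.

  Let $\rho\in L$. Extending $\rho$ to $B(\cK)$, we may write $\rho(y)=\langle\pi(y)\xi,\zeta\rangle$, where
  $\pi$ is a unital $*$-representation and $\|\xi\|,\|\zeta\|\le1$. The identity
  \begin{equation*}
    y-\Theta_m(y)=y\,\frac{1-c_m}2+\frac{1-r_m}2\,y\,\frac{1+c_m}2
  \end{equation*}
  shows that
  \begin{equation*}
    \|\rho\circ\Theta_m-\rho\|\le\tfrac12\|\pi(1-c_m)\xi\|+\tfrac12\|\pi(1-r_m)^*\zeta\| .
  \end{equation*}
  In the commutative case we use instead that $y-\Theta_m(y)=\frac14y(3+c_m)(1-c_m)$, which gives the bound
  $\|\pi(1-c_m)\xi\|$. Either way, $\av\|\rho\circ\Theta_m-\rho\|\le\sqrt\theta=\alpha$.

  Therefore the $n$ sets $\{\rho\in L:\|\rho\circ\Theta_m-\rho\|\le\alpha\}$ cover $L$. By
  Lemma~\ref{lem:wide}(b), one of them is $\varepsilon$-wide. We take this set as $L'$, and we take
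  $x_m$, $\rho_m$, $\Theta_m$ with the corresponding index $m$.
\end{proof}

\begin{thm}
  \l\label{thm:abstract}
  Assume \eqref{eq:star}, and let $L\subset\cA^*$ be bounded but not relatively weakly compact.
  \begin{enumerate}[label=\normalfont{(\alph*)}]
    \item There are $\rho_k\in L$ and $u_k\in\cA$ such that $\inf_k|\rho_k(u_k)|>0$ and
      $\|\sum_{k\le N}\lambda_ku_k\|\le\max_k|\lambda_k|$ for all $N$ and all scalars $\lambda_k$.
    \item If $\cA$ is weak-$*$ closed, then $L$ contains an interpolating sequence.
  \end{enumerate}
\end{thm}

\begin{proof}
  (a) We may assume that $L_0=L$ lies in $\ball(\cA^*)$ and is $\varepsilon$-wide. Inductively, apply
  Lemma~\ref{lem:step} to $L_{k-1}$ with $\alpha=2^{-k}\varepsilon/16$. This yields $x_k$,
  $\rho_k\in L_{k-1}$, $\Theta_k$ and $L_k\subset L_{k-1}$. Put $u_1=x_1$ and
  $u_k=\Theta_1\cdots\Theta_{k-1}x_k$. If all $|\lambda_k|\le1$, then
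  \begin{equation*}
    \sum_{k\le N}\lambda_ku_k=\lambda_1x_1+\Theta_1\big(\lambda_2x_2+\Theta_2(\lambda_3x_3+\cdots)\big)
  \end{equation*}
  has norm at most $1$, by (ii). Since $\rho_k\in L_j$ for $j<k$ and the $\Theta_j$ are contractions,
  (iii) gives
  \begin{equation*}
    \|\rho_k\circ\Theta_1\cdots\Theta_{k-1}-\rho_k\|\le\sum_{j<k}\|\rho_k\circ\Theta_j-\rho_k\|\le\varepsilon/16 .
  \end{equation*}
  Hence $|\rho_k(u_k)|\ge\varepsilon/16$, by (i) and because $\|x_k\|\le1$.

  (b) The weak-$*$ convergent series $J\lambda=\sum_k\lambda_ku_k$ defines a contraction
  $J:\ell^\infty\to\cA$. The functionals $\rho_k\circ J$ correspond to uniformly bounded finitely additive
  measures $\mu_k$ on $\bN$. By Rosenthal's lemma \cite{Rosenthal}, there is an infinite set
  $\Lambda\subset\bN$ such that $|\mu_k|(\Lambda\setminus\{k\})\le\varepsilon/32$ for all $k\in\Lambda$. Let
  $R\lambda=(\rho_k(J\lambda))_{k\in\Lambda}$ for $\lambda\in\ell^\infty(\Lambda)$. Then $R$ lies within
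  $\varepsilon/32$ of a diagonal operator whose entries have modulus at least $\varepsilon/16$. So $R$ is
  invertible, and $E=JR^{-1}$ shows that $(\rho_k)_{k\in\Lambda}$ is interpolating.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  By Theorem~\ref{thm:pick_cutoff}, $\Mult(\cH)$ satisfies \eqref{eq:star}. If the given sequence is
  relatively weakly compact, it has a weakly convergent subsequence by the Eberlein--\v Smulian theorem.
  Otherwise, Theorem~\ref{thm:abstract}(b) gives an interpolating sequence among its terms. The members of
  that sequence are distinct, so we may pass to a subsequence that appears in the original order.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
  (a) Suppose that $T:\cA\to Y$ is not weakly compact. Then $T^*(\ball(Y^*))$ is not relatively weakly
  compact, so it contains an interpolating sequence. The associated map $E$ satisfies
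  $\|TE\lambda\|\ge\|\lambda\|_\infty$. Hence $T$ is bounded below on $E(\ell^\infty)\cong\ell^\infty$.

  (b), (c) A weak-$*$ convergent sequence has no interpolating subsequence, as one sees by interpolating
  $(-1)^k$. So each of its subsequences has a weakly convergent subsequence, and it converges weakly.
  Weakly Cauchy sequences in $\cA^*$ are weak-$*$ convergent, so (c) follows as well.

  (d) Apply (a) to the quotient map.
\end{proof}

\begin{rem}
  A unital $C^*$-algebra satisfies \eqref{eq:star}: take $c_m=1-\min(1,|a_m|/\eta)$. Thus
  Theorem~\ref{thm:abstract}(a) also gives a short proof of Pfitzner's theorem that such algebras have
  property (V).
\end{rem}

\section{Nest algebras and subdiagonal algebras}
\label{sec:nc}

Let $\cM$ be a von Neumann algebra with a faithful normal tracial state $\tau$, and write $L^p$ for
$L^p(\cM,\tau)$. A weak-$*$ closed unital subalgebra $\cA$ is a \emph{finite subdiagonal algebra} if
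$\cA+\cA^\dagger$ is weak-$*$ dense in $\cM$ and the trace preserving conditional expectation onto
$\cA\cap\cA^\dagger$ is multiplicative on $\cA$. The kernel $\cA_0$ of this expectation in $\cA$ is an ideal of
$\cA$ on which $\tau$ vanishes. Examples are the block triangular matrices and $M_N(H^\infty)$. If $\cA$ is
finite subdiagonal, then so are $\cA^\dagger$ and $M_n(\cA)$. We need three standard facts; see
\cite[Section 8]{PX} for an exposition.
\begin{enumerate}[label=\normalfont{(S\arabic*)}]
  \item $\cA=\{x\in\cM:\tau(xz)=0\text{ for all }z\in\cA_0\}$ \cite{Arveson,Exel}.
  \item Every invertible positive element of $\cM$ equals $W^*W$ for some $W$ with $W,W^{-1}\in\cA$
    \cite{Arveson}.
  \item The orthogonal projection $P$ of $L^2$ onto $L^2\ominus\overline{\cA_0}$ is bounded on $L^4$ and on
    $L^{4/3}$, with norm at most an absolute constant \cite{MW,Randri}. The corresponding projection for
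    $M_n(\cA)$ is $P$ applied entrywise.
\end{enumerate}

The first lemma reduces the construction of a cut-off to a linear estimate. Its proof combines duality
with outer factorization, in the spirit of Pisier \cite{Pisier}.

\begin{lem}
  \label{lem:duality}
  Let $a,h\in\cM$ and $\eta>0$, and put
  \begin{equation*}
    \kappa=\sup\{\|aP(hv)\|_2:v\in\ball(\cM)\}.
  \end{equation*}
  Then there is $c\in\ball(\cA)$ with $\|ac\|\le\eta$ and $\|(1-c)h\|_2\le\kappa/\eta$.
\end{lem}

\begin{proof}
  By (S2), $1+\eta^{-2}a^*a=O^*O$ with $O,O^{-1}\in\cA$. Then $\|O^{-1}\|\le1$ and $\|aO^{-1}\|\le\eta$. It
  suffices to find $c'\in\ball(\cA)$ with $\|Oh-c'h\|_2\le\kappa/\eta$, for then $c=O^{-1}c'$ works.

  The set $\ball(\cA)h$ is convex and weakly compact in $L^2$. By (S1), $\cA$ is the dual of the quotient of
  $L^1$ by the closure of $\cA_0$, so $\sup_{c'\in\ball(\cA)}\re\tau(c'hy)=\inf_{z\in\cA_0}\|hy-z\|_1$. By the
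  Hahn--Banach theorem and density, it is therefore enough to prove that
  \begin{equation}
    \label{eq:dual}
    |\tau(Ohy)|\le\|hy-z\|_1+\kappa/\eta
    \qquad(y\in\cM,\ \|y\|_2\le1,\ z\in\cA_0).
  \end{equation}

  Let $N=\|hy-z\|_1$. By polar decomposition, $hy-z=x_1x_2$ with $x_1,x_2\in\cM$ and
  $\|x_1\|_2^2=\|x_2\|_2^2=N$. Given $\lambda,\gamma>0$, use (S2) to write
  \begin{equation*}
    x_2^*x_2+\lambda y^*y+\gamma=W^*W,\qquad W,W^{-1}\in\cA .
  \end{equation*}
  Then $v=yW^{-1}$ and $v'=x_2W^{-1}$ satisfy $\|v\|\le\lambda^{-1/2}$ and $\|v'\|\le1$. Since
  $hv-x_1v'=zW^{-1}\in\cA_0$, we have
  \begin{equation*}
    u:=P(hv)=P(x_1v').
  \end{equation*}
  The second expression gives $\|u\|_2^2\le N$, and the first gives $\|au\|_2^2\le\kappa^2/\lambda$.

  Now $hv-u$ lies in the $L^2$-closure of $\cA_0$, and $\tau$ vanishes on $O\cA_0W$. Hence
  $\tau(Ohy)=\tau(OhvW)=\tau(OuW)$, and
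  \begin{equation*}
    |\tau(Ohy)|\le\tfrac12\big(\|Ou\|_2^2+\|W\|_2^2\big)
    \le N+\frac12\Big(\frac{\kappa^2}{\eta^2\lambda}+\lambda+\gamma\Big).
  \end{equation*}
  Taking the infimum over $\lambda$ and $\gamma$ proves \eqref{eq:dual}.
\end{proof}

The second lemma shows that $\kappa$ is small on average. The contractions $v_m$ may be chosen
independently for each $m$.

\begin{lem}
  \label{lem:average}
  Let $a_m,v_m\in\ball(\cM)$ for $1\le m\le n$, and suppose that $\|\av a_m^*a_m\|\le\delta$. Then
  \begin{equation*}
    \av\|a_mP(hv_m)\|_2^2\le C\delta^{1/4}\|h\|_2^2\qquad(h\in\cM).
  \end{equation*}
\end{lem}

\begin{proof}
  Consider the linear map $S:h\mapsto(a_mP(hv_m))_m$, where the target carries the norms
  $(\av\|\cdot\|_p^p)^{1/p}$. By (S3), $S$ has norm at most $C$ for $p=4$. We will show that its norm is at most
  $C\delta^{1/4}$ for $p=4/3$. Complex interpolation then gives the bound $C\delta^{1/8}$ for $p=2$, which is
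  the assertion.

  Let $z_m=P(hv_m)$ and $w=(\av z_mz_m^*)^{1/2}$. The row $n^{-1/2}(z_1,\ldots,z_n)$ is the entrywise image
  under $P$ of $h$ times the contractive row $n^{-1/2}(v_1,\ldots,v_n)$. So (S3) for $M_n(\cA)$ gives
  \begin{equation*}
    \|w\|_{4/3}\le C\|h\|_{4/3}.
  \end{equation*}
  The polar decomposition of this row gives $z_m=wy_m$, where $y_m\in\cM$ and $\av y_my_m^*\le1$. Thus
  \begin{equation*}
    \av\|w^{2/3}y_m\|_2^2\le\tau(w^{4/3}).
  \end{equation*}
  The positive operator $B_m=w^{1/3}a_m^*a_mw^{1/3}$ is dominated by $w^{2/3}$, so
  \begin{equation*}
    \av\|a_mw^{1/3}\|_4^4=\av\,\tau(B_m^2)\le\av\,\tau(B_mw^{2/3})\le\delta\,\tau(w^{4/3}).
  \end{equation*}
  Since $a_mz_m=(a_mw^{1/3})(w^{2/3}y_m)$, H\"older's inequality yields
  \begin{equation*}
    \big(\av\|a_mz_m\|_{4/3}^{4/3}\big)^{3/4}\le\delta^{1/4}\tau(w^{4/3})^{3/4}\le C\delta^{1/4}\|h\|_{4/3}.
    \qedhere
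  \end{equation*}
\end{proof}

\begin{thm}
  \label{thm:nc_cutoff}
  Let $\cA\subset\cM$ be a finite subdiagonal algebra, a nest algebra in $\cM=B(\cK)$, or
  $H^\infty(\bD,B(\ell^2))$ in $\cM=L^\infty\overline\otimes B(\ell^2)$. Let $\eta,\delta>0$. If
  $a_1,\ldots,a_n\in\ball(\cM)$ and $\|\av a_m^*a_m\|\le\delta$, then there are $c_m\in\ball(\cA)$ satisfying
  \eqref{eq:cutoff} with $\theta=C\eta^{-2}\delta^{1/4}$.
\end{thm}

\begin{proof}
  Suppose first that $\cA$ is finite subdiagonal. Let $h\in\cM$ with $\|h\|_2=1$, and let $\kappa_m$ be the
  number that Lemma~\ref{lem:duality} associates with $a_m$ and $h$. Taking the supremum over
  $v_1,\ldots,v_n$ in Lemma~\ref{lem:average} gives $\av\kappa_m^2\le C\delta^{1/4}$. So there are
  $c_m\in\ball(\cA)$ with $\|a_mc_m\|\le\eta$ and $\av\|(1-c_m)h\|_2^2\le\theta$. The states
  $x\mapsto\tau(xhh^*)$ form a convex set that norms the positive elements, and Lemma~\ref{lem:minimax}
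  completes the proof in this case.

  Next, let $\cA$ be the algebra of all operators that leave a nest $\cN$ invariant. Consider pairs $(\cF,e)$,
  where $\cF$ is a finite subnest of $\cN$ and $e$ is a nonzero finite rank projection that commutes with
  the projections onto the members of $\cF$. These pairs form a directed set, along which $e\to1$ strongly.
  The operators in $e\cM e$ that leave $\cF$ invariant form a block triangular matrix algebra. Apply the
  first case to this algebra and to the elements $(ea_m^*a_me)^{1/2}$. We obtain contractions $c_m=ec_me$ that
  leave $\cF$ invariant and satisfy
  \begin{equation*}
    \|a_mc_m\|\le\eta,\qquad\|\av(e-c_m)^*(e-c_m)\|\le\theta .
  \end{equation*}
  A weak-$*$ cluster point of these tuples lies in $\ball(\cA)^n$. It satisfies \eqref{eq:cutoff}, because the
  norms of operators and of columns are weak-$*$ lower semicontinuous.

  For $H^\infty(\bD,B(\ell^2))$, use the same argument with $e$ the constant projection onto the first $N$
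  coordinates. The compressed algebra is $M_N(H^\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nc}]
  In each of the three cases, $\cA^\dagger$ is an algebra of the same kind; in the last case, reflect the
  circle. By Theorem~\ref{thm:nc_cutoff}, $\cA$ satisfies \eqref{eq:star}. Since $\cA$ is weak-$*$ closed, the
  proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main} apply without change.
\end{proof}

\section{Maximal ideal spaces and Salas spaces}
\label{sec:spectrum}

Write $\Delta$ for the maximal ideal space of $\Mult(\cH)$. We now prove Theorem~\ref{thm:dichotomy} in a
slightly more detailed form.

\begin{thm}
  \label{thm:spectrum}
  Let $\cH$ be a normalized complete Pick space on $X$. If $\Mult(\cH)=\cH$, then the two norms are equivalent
  and $\Mult(\cH)^*$ contains no interpolating sequence. If $\Mult(\cH)\ne\cH$, then the following hold.
  \begin{enumerate}[label=\normalfont{(\alph*)}]
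    \item There is an interpolating sequence $(\rho_k)$ in $\Delta$. Its closure is a copy of $\beta\bN$, and
      $\ell^\infty$ is a quotient algebra of $\Mult(\cH)$.
    \item If the kernel is bounded, then this copy of $\beta\bN$ can be chosen disjoint from the closure of the
      point evaluations.
    \item If $\cH$ is separable, then $\Delta$ has cardinality $2^{\mathfrak c}$.
  \end{enumerate}
\end{thm}

\begin{proof}
  If $\Mult(\cH)=\cH$, the norms are equivalent by the open mapping theorem. So $\Mult(\cH)$ is reflexive and
  does not map onto $\ell^\infty$.

  Suppose that $\Mult(\cH)\ne\cH$. By Theorem~\ref{thm:smirnov}, there is a multiplier $\psi$ with
  $\|\psi\|\le1$ and $\psi(x_0)=0$ such that $1-\psi$ is not invertible. Positivity of the Pick matrix of
  $\psi$ at $x_0$ and $x$ gives
  \begin{equation}
    \label{eq:schwarz}
    |\psi(x)|^2\le1-\frac1{k(x,x)}<1\qquad(x\in X).
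  \end{equation}
  The point $1$ is not isolated in the spectrum of $\psi$. If it were, the associated Riesz idempotent would be a
  nonzero multiplier, and by \eqref{eq:schwarz} it would vanish at every point of $X$. So there are
  $\rho_k\in\Delta$ with $\rho_k(\psi)\ne1$ and $\rho_k(\psi)\to1$.

  No subsequence of $(\rho_k)$ converges weakly. Indeed, let $e$ be a weak-$*$ cluster point of the powers of
  $(1+\psi)/2$ in $\Mult(\cH)^{**}$. Since $|1+\rho_k(\psi)|<2$, we have $e(\rho_k)=0$ for all $k$. A weak limit
  $\rho$ of a subsequence would be a character with $\rho(\psi)=1$, and so $e(\rho)=1$, which is impossible.

  By Theorem~\ref{thm:main}, we may assume that $(\rho_k)$ is interpolating. Then
  $\varphi\mapsto(\rho_k(\varphi))$ is a unital homomorphism onto $\ell^\infty$, and its adjoint maps $\beta\bN$
  homeomorphically onto the closure of $\{\rho_k\}$. This proves (a).

  If the kernel is bounded, \eqref{eq:schwarz} shows that $\sup_X|\psi|<1$. Discarding finitely many $\rho_k$
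  then gives (b). If $\cH$ is separable, then $\Mult(\cH)$ has at most $\mathfrak c$ elements, so $\Delta$ has at
  most $2^{\mathfrak c}$. Since $\beta\bN$ has $2^{\mathfrak c}$ points, (c) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:salas}]
  We use two facts from \cite[Section 5]{AHMR}. A Salas space $\cH$ satisfies $\Mult(\cH)\ne\cH$. Also, the map
  $\rho\mapsto\rho(z)$ sends $\Delta$ onto $\overline\bD$, and its fibers over points of $\bD$ are singletons.

  By Theorem~\ref{thm:spectrum}, $\Mult(\cH)$ maps onto $\ell^\infty$, so it is not separable. The space $\Delta$
  contains $\beta\bN$, so it is not metrizable, and it has cardinality $2^{\mathfrak c}$.

  Pass to a subsequence of $(\rho_k)$ along which $\rho_k(z)$ converges, say to $\zeta$. The cluster points of
  this subsequence form a copy of $\beta\bN\setminus\bN$, which contains a copy of $\beta\bN$. All of them lie in
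  the fiber over $\zeta$, so $|\zeta|=1$. By rotational invariance, all fibers over the circle are homeomorphic.
\end{proof}

Our methods do not cover every algebra that occurs in complete Pick theory. Let $\mathcal L_d$ be the weak-$*$
closed algebra generated by the left creation operators on the full Fock space over $\bC^d$, where $d\ge2$.
The algebra $\mathcal L_d^\dagger$ does not have the cut-off property. To see this, let $a_1,\ldots,a_n$ be the
isometries given by distinct words of equal length, so that $\|\av a_ma_m^*\|\le1/n$. If $r\in\mathcal L_d$ and
$\|ra_m\|\le\eta$, then the constant term of $r$ has modulus at most $\eta$. For $\eta<1$, the vacuum state of
$(1-r)(1-r)^*$ is then at least $(1-\eta)^2$. So the following problem needs a new idea.

\begin{quest}
  Is $\mathcal L_d$ a Grothendieck space? Is the algebra of $B(\ell^2)$-valued multipliers of the Drury--Arveson
  space in $d\ge2$ variables a Grothendieck space?
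\end{quest}

\end{document}
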